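\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}

\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Covering families on Calabi--Yau hypersurfaces}
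\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the number of moduli of a family of varieties
which rationally sweeps out a very general hypersurface of non-negative Kodaira dimension.
The bound improves that of Voisin,
and in the Calabi--Yau case it grows with the dimension already for families of surfaces.
We deduce that a very general quintic threefold is not rationally swept out by $K3$ surfaces,
and that the same holds for very general Calabi--Yau hypersurfaces of dimension at least $17$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $X\subset \proj^{n+1}$ be a smooth complex hypersurface of degree $d\geq n+2$,
and let $\Y\to Z$ be a smooth projective family of connected $r$-folds, $0<r<n$, over a variety $Z$.
Following Voisin \cite{Vo2}, we say that $X$ is (rationally) \textit{swept out} by this family
if there are a variety $T$ of dimension $n-r$, a morphism $T\to Z$, and a dominant rational map
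\begin{equation*}
T\times_{Z}\Y \dashrightarrow X.
\end{equation*}
Neither the degree nor the base locus of this map is restricted.
In the Calabi--Yau case $d=n+2$, a conjecture of Lang predicts that $X$ is swept out by abelian varieties
(see \cite{Vo2}, \cite{LP} \S 7).
Voisin proved that abelian varieties of dimension $\geq 2$ do not sweep out a very general such $X$.
Her theorem does not apply, for any $n$, to the other surfaces with trivial canonical bundle,
because $K3$ surfaces have too many moduli.
Here we settle the $K3$ case for the quintic threefold and for all $n\geq 17$.

This will come from the following estimate.

\begin{theorem}\label{thm: main}
Let $d\geq n+2$ and $c=\dim Z$.
A very general hypersurface of degree $d$ in $\proj^{n+1}$ is not swept out by $\Y\to Z$
in either of the following cases:
\begin{enumerate}
\item $c\leq (\lfloor r/2 \rfloor+1)d-n-2$;
\item $(n,d,r)=(3,5,2)$ and $c\leq 23$.
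\end{enumerate}
\end{theorem}

By very general we mean that the equation lies outside a countable union of proper closed subsets,
which may depend on $\Y\to Z$.
Countably many families can therefore be treated at once.

The same conclusion is obtained in \cite{Vo2} Theorem 1 under the two assumptions
\begin{equation}\label{eqn: Voisin}
c\leq (d+1)r-2n-2, \qquad c\leq (\lfloor r/2 \rfloor+1)d-2n+r-1.
\end{equation}
Thus (1) removes the first of them and relaxes the second by $n-r-1$.
The difference matters most when $d=n+2$.
There \eqref{eqn: Voisin} allows $c\leq 4$ for surfaces and $c\leq 6$ for threefolds, however large $n$ is,
whereas (1) allows $c\leq n+2$ for both.
In particular, a fixed family of varieties of dimension $\geq 2$
sweeps out very general Calabi--Yau hypersurfaces of at most finitely many dimensions.
Since polarized $K3$ surfaces have $19$ moduli, we get the following.

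\begin{corollary}\label{cor: K3}
Let $n=3$ or $n\geq 17$, and let $X\subset \proj^{n+1}$ be a very general hypersurface of degree $n+2$.
Then $X$ is not swept out by $K3$ surfaces.
Every irreducible surface in $X$ through a very general point has a desingularization of positive Kodaira dimension.
\end{corollary}

For the quintic this is predicted by the conjecture of Clemens \cite{Cle}
that there are finitely many rational curves of each degree.
Indeed, projective $K3$ surfaces are covered by elliptic curves (\cite{MM}),
and a covering of $X$ by elliptic curves produces a uniruled divisor (\cite{Vo2} \S 3).
Chang and Ran \cite{CR} proved that no surface in a very general quintic
has a desingularization with nef anticanonical class.
This excludes surfaces whose desingularization is a $K3$ surface,
but not those whose minimal desingularization is a blow-up of one.

Two cases are left open.
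When $4\leq n \leq 16$, Theorem \ref{thm: main} excludes only the $K3$ surfaces of Picard number $\geq 18-n$.
Also, it does not decide Lang's conjecture:
elliptic curves have $r=c=1$, and so miss the inequality (1) by one.
Quartic surfaces, being covered by elliptic curves, show that (1) cannot be relaxed by one for all $(n,d,r)$.

The outline of the proof is that of \cite{Vo2}.
One lets $X$ vary, restricts to the locus where the sweeping variety is constant,
and applies there the method of Nori \cite{No} together with Green's theorem on Koszul complexes \cite{Gr}.
Done directly, this requires exactness up to homological degree $n-r$ for linear systems of codimension up to $c$,
and the two losses add up.
The new point is to separate the $\rho$ directions of $T$ in which the point of $Z$ moves from the remaining directions,
and to use the cohomology of the latter as coefficients.
Then only homological degrees $\leq \rho$ and codimensions $\leq c-\rho$ occur, so the total loss is $c$.
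For the quintic we also need a sharper substitute for Green's theorem.

These statements on Koszul complexes are established in \S \ref{ssec: Koszul}.
In \S \ref{ssec: coefficients} they are turned into a vanishing theorem for cohomology with coefficients.
Theorem \ref{thm: main} and Corollary \ref{cor: K3} are derived from it in \S \ref{ssec: sweeping}.
Varieties are irreducible, and we use the same letter for a local system and its pullbacks.

\section{Proof}

We fix integers $0<r<n$, $d\geq n+2$ and $c\geq 0$.
Let $S=\C[x_{0}, \cdots, x_{n+1}]$, let $U\subset S_{d}$ be the open set of equations of smooth hypersurfaces,
and let $\pi\colon \X\to U$ be the universal hypersurface.

\subsection{Koszul complexes of Jacobian rings}\label{ssec: Koszul}

Let $f\in U$, and let $R=S/J$ be its Jacobian ring.
We abbreviate $A_{q}=R_{(q+1)d-n-2}$.
A linear map $\kappa\colon E\to R_{d}$ from a finite-dimensional vector space defines the Koszul complex
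\begin{equation}\label{eqn: Koszul}
\wedge^{a+1}E\otimes A_{q-1} \to \wedge^{a}E\otimes A_{q} \to \wedge^{a-1}E\otimes A_{q+1},
\end{equation}
whose homology at the middle term will be denoted by $K_{a,q}(E)$.
If $W\subset R_{d}$ is the image of $\kappa$, a splitting $E\simeq W\oplus \ker \kappa$ gives
\begin{equation}\label{eqn: split}
K_{a,q}(E) \simeq \bigoplus_{i\geq 0} \wedge^{i}(\ker \kappa)\otimes K_{a-i,q}(W).
\end{equation}
What we need from $f$ is the following property.

\begin{condition}\label{condition}
We have $K_{a,q}(W)=0$ for all subspaces $W\subset R_{d}$ and all integers $a, q$ such that
\begin{equation*}
a\leq n-r, \qquad a+\codim W\leq c, \qquad q>r/2.
\end{equation*}
\end{condition}

\begin{proposition}\label{prop: Koszul}
In both cases of Theorem \ref{thm: main},
Condition \ref{condition} holds for all $f$ in a nonempty Zariski open set $U^{\circ}\subset U$.
\end{proposition}

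\begin{proof}[Proof in the case (1)]
Green's theorem (\cite{Gr} Theorem 2) says that
if $E\subset S_{d}$ is a base point free subspace of codimension $e$, then
\begin{equation}\label{eqn: Green}
\wedge^{i+1}E\otimes S_{m-d} \to \wedge^{i}E\otimes S_{m} \to \wedge^{i-1}E\otimes S_{m+d}
\end{equation}
is exact whenever $m\geq i+d+e$.
Let $f\in U$ be arbitrary, let $W, a, q$ be as in Condition \ref{condition},
and take for $E$ the inverse image of $W$ in $S_{d}$.
It has codimension $e=\codim W$, and it is base point free because it contains $J_{d}$.
The number $k=(q+1)d-n-2$ satisfies
\begin{equation*}
k\geq d+c \geq d+a+e.
\end{equation*}

The partial derivatives of $f$ form a regular sequence,
so $R$ has a free resolution whose $j$-th term is a sum of copies of $S(-j(d-1))$.
We tensor it with the Koszul complex of $E$.
The spectral sequence of this double complex shows that $K_{a,q}(E)$ has a filtration
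whose $j$-th graded piece is a subquotient of a sum of copies of the homology of \eqref{eqn: Green} for
\begin{equation*}
i=a-j, \qquad m=k+jd-j(d-1)=k+j.
\end{equation*}
All of these vanish by Green's theorem.
Hence $K_{a,q}(E)=0$, and $K_{a,q}(W)=0$ by \eqref{eqn: split}.
\end{proof}

For the case (2) we work with the Jacobian ring of the Fermat quintic,
\begin{equation}\label{eqn: Fermat}
R=\C[x_{0}, \cdots, x_{4}]/(x_{0}^{4}, \cdots, x_{4}^{4}).
\end{equation}
A monomial will mean one which is nonzero in $R$.
The analogous rings in three and four variables have the Hilbert functions
\begin{equation}\label{eqn: Hilbert}
\begin{gathered}
1,\ 3,\ 6,\ 10,\ 12,\ 12,\ 10,\ 6,\ 3,\ 1, \\
1,\ 4,\ 10,\ 20,\ 31,\ 40,\ 44,\ 40,\ 31,\ 20,\ 10,\ 4,\ 1.
\end{gathered}
\end{equation}
So $R$ has $101$ monomials in each of the degrees $5$ and $10$,
and a given variable divides $61$ of those of degree $5$.

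\begin{lemma}\label{lem: monomials}
Let $\mathcal{A}$ and $\mathcal{B}$ be nonempty sets of monomials of degree $5$ in the ring \eqref{eqn: Fermat}.
If $uv=0$ for all $u\in \mathcal{A}$ and $v\in \mathcal{B}$, then $|\mathcal{A}|+|\mathcal{B}|\leq 78$.
\end{lemma}

\begin{proof}
Suppose not.
Passing to subsets and using the symmetry, we may assume
$|\mathcal{A}|+|\mathcal{B}|=79$ and $k:=|\mathcal{A}|\leq 39$.
Put $\sigma=(x_{0}\cdots x_{4})^{3}$.
The map $v\mapsto \sigma/v$ is a bijection from the monomials of degree $5$ to those of degree $10$,
and $uv\ne 0$ exactly when $u$ divides $\sigma/v$.
Therefore at most $101-|\mathcal{B}|=k+22$ monomials of degree $10$ are divisible by a member of $\mathcal{A}$.

Order the monomials lexicographically with $x_{0}>\cdots >x_{4}$.
By the theorem of Clements and Lindstr\"om \cite{CL},
among all sets of $k$ monomials of a given degree,
the set of the $k$ largest ones has the fewest multiples in each higher degree.
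Let $\nu(k)$ be the number of multiples of degree $10$ of the $k$ largest monomials of degree $5$.
Reading the numbers from \eqref{eqn: Hilbert}, we find:
\begin{equation*}
\begin{array}{c|l|l}
k & \text{the $k$ largest monomials} & \nu(k) \\ \hline
1 & x_{0}^{3}x_{1}^{2} & 12+12=24 \\
2 & x_{0}^{3}x_{1}^{2}, \ x_{0}^{3}x_{1}x_{2} & 24+9=33 \\
11 & \text{the multiples of $x_{0}^{3}$, and $x_{0}^{2}x_{1}^{3}$} & 40+12=52 \\
30 & \text{the multiples of $x_{0}^{2}$} & 40+31=71
\end{array}
\end{equation*}
Since $\nu$ is nondecreasing, the four rows give $\nu(k)\geq k+23$ for
$k=1$, for $2\leq k \leq 10$, for $11\leq k \leq 29$ and for $30\leq k \leq 39$ respectively.
This is a contradiction.
\end{proof}

The main case below is a form of the symmetrizer lemma (\cite{DG}) for subspaces of $R_{5}$.

\begin{proof}[Proof of Proposition \ref{prop: Koszul} in the case (2)]
Here $A_{q}=R_{5q}$, which is zero for $q\geq 4$.
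So we have to consider $a\in \{ 0, 1\}$, $q\in \{ 2, 3\}$, and subspaces $W$ with
\begin{equation*}
\dim W\geq 78+a.
\end{equation*}
Fix $a$, $q$ and $\dim W$.
The pairs $(f, W)$ with $K_{a,q}(W)\ne 0$ form a closed subset of a Grassmann bundle over $U$.
Its image in $U$ is closed, so it is enough to show that it has empty fiber over the Fermat quintic.
This fiber is a projective set stable under the action of $(\C^{\times})^{5}$ on the ring \eqref{eqn: Fermat}.
If it is nonempty, it contains a fixed point.
Hence we may assume that $W$ is spanned by a set $\mathcal{W}$ of monomials.
We dualize \eqref{eqn: Koszul} by means of the perfect pairings $R_{j}\times R_{15-j}\to R_{15}\simeq \C$.

The dual of $K_{0,3}(W)$ is the annihilator of $W$ in $R_{0}$, which is zero.
The dual of $K_{1,3}(W)$ is the space of linear forms $\lambda$ on $W$ with $\lambda(u)v=\lambda(v)u$ for all $u, v\in W$.
It is zero because $\dim W\geq 2$.
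The dual of $K_{0,2}(W)$ is the annihilator of $W$ in $R_{5}$.
It is spanned by monomials, and hence is zero by Lemma \ref{lem: monomials}, since $1+|\mathcal{W}|\geq 79$.

The dual of $K_{1,2}(W)$ is the homology of
\begin{equation*}
R_{0}\to \Hom(W, R_{5}) \to \Hom(\wedge^{2}W, R_{10}).
\end{equation*}
So we must show, assuming $|\mathcal{W}|\geq 79$, that a linear map $\psi\colon W\to R_{5}$ with
\begin{equation}\label{eqn: symmetrizer}
u\psi(v)=v\psi(u) \qquad (u, v\in W)
\end{equation}
is a multiple of the inclusion.
We may assume that $\psi$ is a nonzero eigenvector of the torus.
Then there is a Laurent monomial $t$ of degree $0$ such that $\psi(u)=\lambda_{u}ut$ for $u\in \mathcal{W}$,
where the scalar $\lambda_{u}$ is zero unless $ut$ is a monomial of $R$.
Let $\lambda$ be a nonzero value taken by the $\lambda_{u}$, and put
\begin{equation*}
\mathcal{A}=\{ \, ut \mid u\in \mathcal{W}, \ \lambda_{u}=\lambda \, \}, \qquad
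\mathcal{B}=\{ \, v\in \mathcal{W} \mid \lambda_{v}\ne \lambda \, \}.
\end{equation*}
By \eqref{eqn: symmetrizer}, the product of any member of $\mathcal{A}$ with any member of $\mathcal{B}$ is zero.
As $|\mathcal{A}|+|\mathcal{B}|=|\mathcal{W}|\geq 79$, Lemma \ref{lem: monomials} forces $\mathcal{B}$ to be empty.
Thus $\lambda_{u}=\lambda$ for all $u\in \mathcal{W}$.
If $t\ne 1$, some variable has negative exponent in $t$ and so divides every member of $\mathcal{W}$.
This is impossible because $|\mathcal{W}|>61$.
Hence $t=1$ and $\psi(u)=\lambda u$.
\end{proof}

\subsection{Cohomology with coefficients}\label{ssec: coefficients}

From now on we assume that we are in one of the cases of Theorem \ref{thm: main},
and take $U^{\circ}$ as in Proposition \ref{prop: Koszul}.
Let $\HH\subset R^{n}\pi_{\ast}\Q$ be the variation of Hodge structures on the primitive cohomology.

All variations below are direct summands of the cohomology of smooth projective families.
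Let $\EE$ be such a variation, of weight $w$, on a smooth quasi-projective scheme $N$.
Let $(\mathcal{E}, F^{\bullet})$ be the associated filtered flat bundle.
Its holomorphic de Rham complex $\DR(\EE)$ is filtered by the subcomplexes $F^{p}\DR(\EE)$
with terms $\Omega_{N}^{a}\otimes F^{p-a}\mathcal{E}$.
We use two facts from Saito's theory \cite{Sa}.
First, $H^{k}(N, \EE)$ has a mixed Hodge structure of weights $\geq k+w$, functorial in $N$ and $\EE$.
Second, its Hodge filtration is induced by a filtered complex on a compactification of $N$
which restricts to $(\DR(\EE), F^{\bullet})$ on $N$.
Consequently
\begin{equation}\label{eqn: F in G}
F^{p}H^{k}(N, \EE_{\C}) \subset {\rm Im}\bigl( H^{k}(N, F^{p}\DR(\EE)) \to H^{k}(N, \EE_{\C}) \bigr).
\end{equation}
In particular, if $F^{m+1}\mathcal{E}=0$, then
\begin{equation}\label{eqn: trivial bound}
F^{p}H^{k}(N, \EE_{\C})=0 \qquad \text{for } p>\min(k, \dim N)+m.
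\end{equation}

The next statement is proved by Nori's method (\cite{No}, \cite{Vo1} Chapter 8),
carried out with an auxiliary coefficient system.

\begin{proposition}\label{prop: vanishing}
Let $\rho, l\geq 0$ be integers with $\rho+l=n-r$.
Let $N\to U^{\circ}$ be a morphism from a smooth quasi-projective scheme
whose differential has cokernel of dimension $\leq c-\rho$ at every point.
Let $\VV=R^{l}\tau_{\ast}\Q$ for a smooth projective morphism $\tau$ with target $N$.
Then:

(1) $H^{k}(N, \VV\otimes \HH)=0$ for $k<\rho$.

(2) $H^{\rho}(N, \VV\otimes \HH)$ is zero if $r$ is odd,
and is a sum of copies of the Tate structure $\Q(r/2-n)$ if $r$ is even.
\end{proposition}

\begin{proof}
Put $\EE=\VV\otimes \HH$ and fix $k\leq \rho$.
We first show that
\begin{equation}\label{eqn: F vanish}
F^{p}H^{k}(N, \EE_{\C})=0 \qquad \text{for } p>k+l+r/2.
\end{equation}
By \eqref{eqn: F in G}, it suffices to prove that for all such $p$
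the complex of vector bundles $\Gr_{F}^{p}\DR(\EE)$ is exact in degrees $a\leq k$.
This can be checked on the fibers.

Write $\mathcal{V}^{i}$ and $\mathcal{H}^{q}$ for the Hodge bundles of $\VV$ and $\HH$
of types $(i, l-i)$ and $(q, n-q)$.
The term of $\Gr_{F}^{p}\DR(\EE)$ in degree $a$ is
\begin{equation*}
\bigoplus_{i=0}^{l} \Omega_{N}^{a}\otimes \mathcal{V}^{i}\otimes \mathcal{H}^{p-a-i}.
\end{equation*}
The differential is the sum of a part coming from $\VV$, which lowers $i$,
and a part coming from $\HH$, which preserves $i$.
Filtering by $i$, we are reduced to the exactness of
\begin{equation}\label{eqn: IVHS}
\Omega_{N}^{a-1}\otimes \mathcal{H}^{q+1} \to
\Omega_{N}^{a}\otimes \mathcal{H}^{q} \to
\Omega_{N}^{a+1}\otimes \mathcal{H}^{q-1}
\end{equation}
for $a\leq k$ and $q=p-a-i>r/2$.

Take a point of $N$, with tangent space $E$ and image $f\in U^{\circ}$.
Let $\kappa\colon E\to S_{d}\to R_{d}$ be given by the differential of $N\to U$.
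By Griffiths' description of the cohomology of hypersurfaces (\cite{Vo1} Chapter 6),
the fiber of $(\mathcal{H}^{q})^{\vee}\simeq \mathcal{H}^{n-q}$ is $A_{q}$,
and $\xi\in E$ acts as multiplication by $\kappa(\xi)$, up to a nonzero constant depending only on $q$.
Thus the fiber of \eqref{eqn: IVHS} is dual to \eqref{eqn: Koszul}, up to such constants.
The image $W$ of $\kappa$ has codimension $\leq c-\rho$, and $a\leq \rho\leq n-r$.
Condition \ref{condition} and \eqref{eqn: split} now give $K_{a,q}(E)=0$.
This proves \eqref{eqn: F vanish}.

Suppose that the type $(p, p')$ occurs in the mixed Hodge structure $H^{k}(N, \EE)$.
By \eqref{eqn: F vanish} and Hodge symmetry, both $p$ and $p'$ are at most $k+l+r/2$.
Since the weights are $\geq k+l+n$, we get
\begin{equation*}
k+l+n \: \leq \: p+p' \: \leq \: 2k+2l+r \: = \: (k+l+n)+(k-\rho).
\end{equation*}
Hence $k=\rho$ and $p=p'=\rho+l+r/2=n-r/2$.
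Both assertions follow.
\end{proof}

\subsection{Sweeping families}\label{ssec: sweeping}

We turn to Theorem \ref{thm: main}.
Write $\eta\colon \Y\to Z$ for the given family,
and choose a countable algebraically closed subfield $k_{0}\subset \C$ over which it is defined.
Suppose that it sweeps out a hypersurface whose coefficients are algebraically independent over $k_{0}$.
We shall reach a contradiction.

The data of the sweeping are defined over a finitely generated $k_{0}$-subalgebra of $\C$.
Spreading them out and extending scalars to $\C$, we obtain
a variety $B$ with a smooth morphism $B\to U^{\circ}$,
a family $\T\to B$ of varieties of dimension $n-r$,
a morphism $\T\to Z$, and a dominant rational map over $B$
\begin{equation*}
\varphi : \T\times_{Z}\Y \dashrightarrow B\times_{U}\X.
\end{equation*}
Replace $Z$ by the closure of the image of $\T$, so that now $\dim Z\leq c$.
Let $M$ be the closure of the image of $\T$ in $B\times Z$, and put
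\begin{equation*}
\rho=\dim M-\dim B, \qquad l=\dim \T-\dim M=n-r-\rho.
\end{equation*}
After shrinking $M$ and $Z$ and replacing $\T$ by a birational model, we may assume that
\begin{itemize}
\item $M$ and $Z$ are smooth and quasi-projective;
\item $\tau\colon \T\to M$ is smooth and projective, of relative dimension $l$;
\item $\mu\colon M\to Z$ is smooth and is a topological fiber bundle (\cite{Ve}).
\end{itemize}
We denote by $M_{b}$ and $M^{z}$ the fibers of $M$ over $b\in B$ and $z\in Z$.

Let $\VV=R^{l}\tau_{\ast}\Q$.
The Hodge classes of type $(r/2, r/2)$ on a very general fiber of $\eta$
define a subvariation $\LL_{0}$ of $R^{r}\eta_{\ast}\Q$ of this type; it is zero when $r$ is odd.
Using a polarization we write $R^{r}\eta_{\ast}\Q=\LL_{0}\oplus \LL$.
Then $\LL_{z}$ has no nonzero Hodge class for very general $z$.

Put $\PP=\T\times_{Z}\Y$, and let $g\colon \PP\to M$ be the projection.
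Its fibers are the products of a fiber of $\tau$ and a fiber of $\eta$.
As $g$ and $\pi$ are smooth and projective, there are isomorphisms
\begin{equation}\label{eqn: decomposition}
Rg_{\ast}\Q \simeq \bigoplus_{i,j}(R^{i}\tau_{\ast}\Q\otimes R^{j}\eta_{\ast}\Q)[-i-j], \qquad
R\pi_{\ast}\Q \simeq \bigoplus_{m}R^{m}\pi_{\ast}\Q[-m]
\end{equation}
in the derived categories of mixed Hodge modules on $M$ and on $U$ (\cite{Sa} \S 4.5).
We choose them so as to induce the natural identifications on cohomology sheaves.
Their tensor product gives an isomorphism of mixed Hodge structures
\begin{equation}\label{eqn: total}
H^{2n}(\PP\times_{U}\X, \Q) \simeq
\bigoplus_{a+i+j+m=2n}H^{a}(M, R^{i}\tau_{\ast}\Q\otimes R^{j}\eta_{\ast}\Q\otimes R^{m}\pi_{\ast}\Q).
\end{equation}
The closure $\Gamma$ of the graph of $\varphi$ has codimension $n$ in $\PP\times_{U}\X$.
Let
\begin{equation*}
\gamma \in H^{\rho}(M, \VV\otimes \LL\otimes \HH)
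\end{equation*}
be the component of $[\Gamma]$ in this direct summand of \eqref{eqn: total}.
It is a rational class lying in $F^{n}$.
We compute it along the two fibrations of $M$.

\begin{claim}\label{claim: nonzero}
The restriction of $\gamma$ to $M_{b}$ is nonzero for general $b\in B$.
\end{claim}

\begin{proof}
For general $b$, the fibers $M_{b}$ and $\PP_{b}$ are smooth of dimension $\rho$ and $n$,
and $[\Gamma]$ restricts to the class in $H^{2n}(\PP_{b}\times X_{b}, \Q)$
of the graph $\Gamma_{b}$ of the dominant map $\varphi_{b}\colon \PP_{b}\dashrightarrow X_{b}$.
The second isomorphism in \eqref{eqn: decomposition} is pulled back from $U$, and $M_{b}$ maps to a point of $U$.
Therefore \eqref{eqn: total} restricts over $M_{b}$ to the K\"unneth decomposition for $\PP_{b}\times X_{b}$,
followed by the decomposition of $H^{\ast}(\PP_{b}, \Q)$ given by the first isomorphism.
In degree $n$ the latter is
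\begin{equation}\label{eqn: fiber}
H^{n}(\PP_{b}, \Q) \simeq \bigoplus_{a+i+j=n}H^{a}(M_{b}, R^{i}\tau_{\ast}\Q\otimes R^{j}\eta_{\ast}\Q).
\end{equation}

Since $d\geq n+2$, there is a nonzero canonical form $\omega$ on $X_{b}$, and its class is primitive.
The contraction of $[\Gamma_{b}]$ with $\omega$ is, up to sign, the class of $\varphi_{b}^{\ast}\omega$.
This is a nonzero $n$-form which extends holomorphically to a smooth compactification of $\PP_{b}$.
By the degeneration of the logarithmic Hodge spectral sequence (\cite{De}),
its class is a nonzero element of $F^{n}H^{n}(\PP_{b}, \C)$.

By \eqref{eqn: trivial bound}, a summand of \eqref{eqn: fiber} can have $F^{n}\ne 0$ only if
\begin{equation*}
\min(a, \rho)+\min(i, l)+\min(j, r)\geq n=\rho+l+r,
\end{equation*}
that is, only if $(a, i, j)=(\rho, l, r)$.
For the same reason $F^{n}$ vanishes on $H^{\rho}(M_{b}, \VV\otimes \LL_{0})$, because $r/2<r$.
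So the class of $\varphi_{b}^{\ast}\omega$ lies in $H^{\rho}(M_{b}, \VV\otimes \LL)\otimes \C$.
It is then, up to sign, the contraction of $\gamma|_{M_{b}}$ with $\omega$, and hence $\gamma|_{M_{b}}\ne 0$.
\end{proof}

\begin{claim}\label{claim: zero}
We have $\gamma=0$.
\end{claim}

\begin{proof}
Every fiber $M^{z}$ is a smooth subscheme of $B$, of codimension
\begin{equation*}
\dim B-(\dim M-\dim Z)=\dim Z-\rho\leq c-\rho.
\end{equation*}
Since $B\to U^{\circ}$ is smooth, Proposition \ref{prop: vanishing} applies to $N=M^{z}$.
Put $\EE=\VV\otimes \HH$.
As $\mu$ is a fiber bundle, $R^{k}\mu_{\ast}\EE$ is a local system with stalks $H^{k}(M^{z}, \EE)$,
and it is zero for $k<\rho$ by Proposition \ref{prop: vanishing} (1).
The local system $\LL$ comes from $Z$, so the Leray spectral sequence of $\mu$ gives
\begin{equation*}
H^{\rho}(M, \LL\otimes \EE) \simeq H^{0}(Z, \LL\otimes R^{\rho}\mu_{\ast}\EE).
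\end{equation*}
Since $Z$ is connected, the restriction map
\begin{equation*}
H^{\rho}(M, \LL\otimes \EE) \to \LL_{z}\otimes H^{\rho}(M^{z}, \EE)
\end{equation*}
is therefore injective for every $z$.
It is a morphism of mixed Hodge structures.
By Proposition \ref{prop: vanishing} (2), its target is zero if $r$ is odd,
and is a sum of copies of $\LL_{z}(r/2-n)$ if $r$ is even.
In the latter case the image of $\gamma$ is a tuple of rational classes in $F^{r/2}\LL_{z}$,
in other words of Hodge classes.
These are zero when $z$ is very general.
\end{proof}

Claims \ref{claim: nonzero} and \ref{claim: zero} contradict each other, and Theorem \ref{thm: main} is proved.

\begin{proof}[Proof of Corollary \ref{cor: K3}]
Polarized $K3$ surfaces and polarized abelian surfaces are parametrized by countably many
Deligne--Mumford stacks of finite type, of dimension $19$ and $3$ respectively.
Taking \'etale charts, we obtain countably many smooth projective families $\Y\to Z$ with $\dim Z\leq 19$
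such that any projective family of $K3$ or abelian surfaces is pulled back from one of them
after a dominant generically finite base change.
For $r=2$ and $d=n+2$, the inequality (1) of Theorem \ref{thm: main} reads $c\leq n+2$.
So for $n\geq 17$ by (1), and for $n=3$ by (2), a very general $X$ is swept out by none of these families.

The irreducible surfaces in $X$ fall into countably many families admitting simultaneous desingularizations,
and the Kodaira dimension is constant in each of them.
It remains to see that no such family with Kodaira dimension $\leq 0$ dominates $X$.
If one did, we could cut its base down to a variety $T$ of dimension $n-2$ while keeping it dominant.
The Kodaira dimension would be $0$, because $X$ is not uniruled.
By the classification of surfaces, the geometric generic fiber over $T$
would be rationally dominated by a $K3$ or abelian surface.
After a dominant generically finite base change of $T$, one of the above families would then sweep out $X$.
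\end{proof}

\end{document}
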